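\documentclass{article}
\usepackage{amsmath, amssymb, amsthm, hyperref}
\usepackage[margin=1.25in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rmk}{Remark}[section]
\newtheorem{question}{Question}[section]

\newcommand\R{\mathbb{R}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Tub}{\operatorname{Tub}}

\title{Growth of generalized diagonals in polygonal billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Take any polygonal billiard table, with no assumption on its angles. We show that for all large $R$ it has at least $cR^2/(\log R)^2$ trajectories of length at most $R$ that join two corners. So the growth exponent of these trajectories is at least $2$ in every polygon, and the complexity of every convex polygon is at least $c'n^3/(\log n)^2$. This is the cubic lower bound conjectured by Gutkin, up to the logarithmic factor; the earlier general bound was of order $n^2$. We also show that the logarithm can be dropped on a positive proportion of all scales, even within a prescribed sector, and that on an irrational table the count is bounded below in each open subset of phase space in proportion to its volume. The proofs carry the covering argument for saddle connections on translation surfaces over to arbitrary flat cone surfaces, where recurrence in moduli space is replaced by a bound on the volume of long empty rectangles.
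\end{abstract}

\tableofcontents

\section{Introduction}

A billiard trajectory in a polygon that runs from one corner to another is called a \emph{generalized diagonal}. These trajectories mark the places where a beam of orbits is cut into pieces with different futures, so their number measures how complicated the billiard is. A heuristic count, treating the corners of the unfolded table as points of positive density in the plane, predicts that about $R^2$ of them have length at most $R$.

For tables whose angles are rational multiples of $\pi$, Masur confirmed this prediction \cite{masur1988,masur1990}. His proof, like its later refinements, unfolds the table to a compact translation surface and moves that surface around in moduli space by $SL_2(\R)$. For other tables there is no compact unfolding and no such action. Gutkin conjectured that the complexity of every polygon is at least cubic \cite{gutkin2012}, which for convex tables is equivalent to a quadratic lower bound for generalized diagonals. To our knowledge, the best bound valid for all tables has been Troubetzkoy's quadratic bound on the complexity \cite{troubetzkoy1998}, which corresponds to only \emph{linear} growth of the number of diagonals.

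The main result of this paper (Theorem \ref{thm:lower}) gives the conjectured exponent for every polygon. The bound falls short of the exact conjectured order by a factor of $(\log R)^2$. We remove this factor on a positive proportion of scales (Theorem \ref{thm:sector}), but not on all of them.

\subsection{Basic definitions.}
A \emph{flat cone surface} is a closed, connected, oriented surface $X$ with a metric that is locally Euclidean outside a finite nonempty set $\Sigma$ of \emph{vertices}, such that each $p\in\Sigma$ has a neighborhood isometric to a Euclidean cone of some angle $\theta_p>0$. The value $\theta_p=2\pi$ is allowed. We write
$$A=\area(X),\qquad \Theta=\sum_{p\in\Sigma}\theta_p,\qquad X'=X-\Sigma .$$
We fix $r_0>0$ such that the closed balls of radius $r_0$ about the vertices are disjoint Euclidean cones. The \emph{holonomy group} is the group of rotations obtained by parallel transport around loops in $X'$.

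A \emph{saddle connection} is an oriented geodesic segment $s$ that meets $\Sigma$ exactly at its endpoints. Its length satisfies $|s|\ge r_0$. Let $N(R)$ be the number of saddle connections of length at most $R$.

The directions leaving a vertex $p$ form a circle of length $\theta_p$. A \emph{sector} $I$ is a finite union of nondegenerate arcs in these circles, and $|I|$ is its total length. We write $N(R,I)$ for the number of saddle connections of length at most $R$ whose initial direction is in $I$.

The \emph{phase space} is the unit tangent bundle $M=T_1X'$. It carries the Liouville measure $\mu$, which is locally area times angle. Thus $\mu(M)=2\pi A$, and we put $\bar\mu=\mu/(2\pi A)$. The geodesic flow $\phi_t$ is defined almost everywhere and preserves $\mu$. For a saddle connection $s$, let $\eta_s$ be the probability measure on $M$ given by normalized arc length on the tangent vectors of $s$.

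\subsection{Main results.}
Throughout, $c_0=10^{-9}$. We have not tried to optimize any constant.

\begin{thm}[Lower bound]
For every flat cone surface $X$ there is $R_0(X)$ such that for all $R>R_0(X)$,
$$N(R)\ge c_0\cdot\frac{\Theta^2}{A}\cdot\frac{R^2}{(\log R)^2}.$$
In particular $\liminf_{R\to\infty}\log N(R)/\log R\ge 2$.
\label{thm:lower}
\end{thm}

By Masur's upper bound for translation surfaces, the exponent $2$ cannot be raised. The next result has no logarithm and applies to any sector, but it covers only some of the scales.

\begin{thm}[Sectors]
Let $X$ be a flat cone surface and $I$ a sector. Then the set of $t>0$ for which
$$N(e^t,I)\ge 10^{-4}\cdot\frac{|I|^2}{A}\cdot e^{2t}$$
has lower density at least $1/4$.
\label{thm:sector}
\end{thm}

When the holonomy is infinite, Theorem \ref{thm:lower} can be localized to any open set, with a constant that does not depend on the set.

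\begin{thm}[Local lower bound]
Suppose that $X$ has infinite holonomy group. For every open $O\subset M$ there is $R_0(X,O)$ such that for all $R>R_0(X,O)$,
$$\sum_{|s|\le R}\eta_s(O)\ge c_0\cdot\bar\mu(O)\cdot\frac{\Theta^2}{A}\cdot\frac{R^2}{(\log R)^2}.$$
\label{thm:local}
\end{thm}

The hypothesis holds as soon as one cone angle is an irrational multiple of $\pi$. No Diophantine condition is needed.

\subsection{Billiards and complexity.}
Let $P$ be a polygon, and let $\Theta_P$ be the sum of its interior angles. Let $N_P(R)$ be the number of oriented generalized diagonals of length at most $R$, sides included. Code a billiard orbit by the sequence of sides that it hits. The \emph{complexity} $p(n)$ is the number of words of length $n$ that occur.

\begin{cor}
For every polygon $P$ and all large $R$,
$$N_P(R)\ge c_0\cdot\frac{\Theta_P^2}{\area(P)}\cdot\frac{R^2}{(\log R)^2},$$
and $\limsup_{R\to\infty}N_P(R)/R^2>0$. If $P$ is convex, then there is $c>0$ such that
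$$p(n)\ge c\,\frac{n^3}{(\log n)^2}\quad\text{for all }n\ge2,\qquad\text{and}\qquad\limsup_{n\to\infty}\frac{p(n)}{n^3}>0 .$$
\label{cor:billiards}
\end{cor}

\begin{proof}[Proof (assuming Theorems \ref{thm:lower} and \ref{thm:sector})]
Glue two copies of $P$ along the boundary. This gives a flat cone surface with $A=2\area(P)$ and $\Theta=2\Theta_P$. Each saddle connection projects to a generalized diagonal of the same length, and each diagonal has at most two lifts. So $N_P(R)\ge N(R)/2$, which gives the claims about $N_P$.

For convex $P$, Cassaigne-Hubert-Troubetzkoy \cite{cht2002} proved that $p(n)=\sum_{j=0}^{n-1}N_c(j)$. Here $N_c(j)$ counts the oriented generalized diagonals made of at most $j$ segments, with the convention that each corner counts as a diagonal with no segments and that the sides are not counted. The number of reflections that a trajectory can make in unit time is bounded in terms of $P$. Hence there is $C$ with $N_c(j)\ge N_P(j/C)-C$ for all large $j$. Since $p(2n)\ge nN_c(n)$, the claims about $p$ follow.
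\end{proof}

\subsection{Analogy with translation surfaces.}
Our model is Dozier's lower bound for saddle connections in a sector of a translation surface (\cite{dozier2019}, Theorem 1.5), whose constant does not depend on the sector. Theorems \ref{thm:sector} and \ref{thm:local} are both analogs of it.

Dozier's argument, which builds on Masur \cite{masur1988} and Marchese-Trevi\~no-Weil \cite{mtw2018}, has two steps. First, a surface that has been rotated and then stretched by a diagonal matrix always has a saddle connection of bounded length. It follows that any arc of directions is covered by small intervals around the directions of saddle connections, and comparing lengths bounds $\sum 1/|s|$ from below. Second, a recurrence estimate for arcs in moduli space (\cite{dozier2019}, Proposition 2.1) gives a quadratic upper bound. This prevents the short saddle connections, whose intervals are the largest, from doing most of the covering.

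The first step survives on a flat cone surface, and it leads to Theorem \ref{thm:sector}. The second step is not available, and we get around it with two changes. We cover phase space by tubes around saddle connections, instead of covering directions by intervals. These tubes all obey the same volume bound, so short saddle connections have no advantage. We then have to show that the tubes cover a definite part of phase space, that is, that few orbits sit inside long thin rectangles containing no vertex. On a translation surface such a rectangle becomes a large empty square after rotating and stretching, so this is again a recurrence statement. But it can be formulated, and proved, without a moduli space.

\subsection{Previous work.}
Katok \cite{katok1987} proved that the number of generalized diagonals grows subexponentially in every polygon, and Scheglov \cite{scheglov2020} improved this upper bound for almost every triangle. In the rational case, Masur's bounds were refined by Eskin-Masur \cite{em2001} and localized to sectors by Dozier \cite{dozier2019}. Together with \cite{cht2002}, they show that rational convex polygons have cubic complexity.

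For lower bounds on irrational tables, the closest results are Troubetzkoy's bound $p(n)\ge cn^2$ \cite{troubetzkoy1998}, and the theorem of Krueger-Nogueira-Troubetzkoy \cite{knt} that a typical polygon has cubic complexity and quadratically many diagonals along certain subsequences. Corollary \ref{cor:billiards} raises the exponent in the first result by one. It also extends the lower bounds in the second from typical tables to all tables (all convex tables, in the case of complexity). Gutkin-Rams \cite{gr2009} obtained exact formulas for related counting functions averaged over a base point, but such averages say nothing about the corners themselves. Galperin-Kr\"uger-Troubetzkoy \cite{gkt1995} showed that a non-periodic orbit cannot stay away from the corners. Proposition \ref{prop:empty} below is a quantitative statement in the same direction.

The analytic tool that we use, Lemma \ref{lemma:energy}, is the flat case of the Fourier calculus of Guillemin-Kazhdan \cite{gk1980}. It can also be read as a velocity averaging estimate in the sense of \cite{glps1988}. Forni \cite{forni1997} introduced closely related identities in the study of translation surfaces. We understand that the recently announced proof of ergodicity for irrational triangles \cite{openai2026} also rests on Fourier expansion in the angle. We do not use that result, or ergodicity in any form.

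\subsection{Outline.}
\begin{itemize}
\item In Section \ref{sec:lower} we state Proposition \ref{prop:empty}, the bound on empty rectangles. We then construct the tubes and deduce Theorem \ref{thm:lower}.
\item Section \ref{sec:sector} proves Theorem \ref{thm:sector}. It uses the notation of Section \ref{sec:lower}, but not Proposition \ref{prop:empty}.
\item In Section \ref{sec:local} we state Proposition \ref{prop:spread}, which says that empty rectangles cannot crowd into one part of phase space, and deduce Theorem \ref{thm:local}.
\item Section \ref{sec:energy} proves both propositions from an energy inequality.
\item Section \ref{sec:questions} lists what remains open.
\end{itemize}

\section{Proof of Theorem \ref{thm:lower} (Lower bound)}
\label{sec:lower}

\paragraph{Free rectangles.}
Let $z\in M$ have base point $x$. Identify $T_xX'$ with $\R^2$ by the orientation-preserving isometry that sends $z$ to $(1,0)$. The exponential map $\exp_z$ of $X'$ is then defined on an open star-shaped subset of $\R^2$. Since $X'$ is flat, $\exp_z$ is a local isometry on this set.

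\begin{defn}
A convex set $B\subset\R^2$ containing the origin is \emph{free at $z$} if it lies in the domain of $\exp_z$. We write $F(B)$ for the set of $z\in M$ at which $B$ is free, and we put
$$F(w,T)=F\big([-T,T]\times[-w,w]\big).$$
\end{defn}

So $B$ is free at $z$ if it can be laid out on the surface, in the frame given by $z$, without touching a vertex. It is allowed to overlap itself. If $B$ is compact, then $F(B)$ is open.

For $b$ in the domain of $\exp_z$, let $z_b\in M$ be the image under $\exp_z$ of the vector $(1,0)$ at $b$. In particular $z_{(t,0)}=\phi_tz$. Local isometries take straight segments to geodesics, so
\begin{equation}
\label{eq:translate}
\text{if $B$ is free at $z$ and $b\in B$, then $B-b$ is free at $z_b$.}
\end{equation}

The following estimate is the main technical input. It is proved in Section \ref{sec:energy}.

\begin{prop}
There is $w_0(X)>0$ such that for all $0<w<w_0(X)$ and $T\ge w$,
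$$\bar\mu\big(F(w,T)\big)^2\le 20\cdot\frac{A}{\Theta}\cdot\frac{\log(1/w)}{wT}.$$
\label{prop:empty}
\end{prop}

\paragraph{Tubes.}
Fix $0<w<r_0/4$. Let $M_w$ be the set of $z$ at which $\{0\}\times[-w,w]$ is free. Its complement lies over the closed $w$-neighborhood of $\Sigma$, so $\bar\mu(M_w)\to1$ as $w\to0$. For $z\in M_w$, define $\tau_\pm(z)\in(0,\infty]$ by
\begin{align*}
\tau_+(z)&=\sup\{t\ge0: [0,t]\times[-w,w]\text{ is free at }z\},\\
\tau_-(z)&=\sup\{t\ge0: [-t,0]\times[-w,w]\text{ is free at }z\}.
\end{align*}

Suppose that both are finite. Then $(-\tau_-,\tau_+)\times[-w,w]$ is free at $z$. Since $X$ is complete, $\exp_z$ extends continuously to the closure of this rectangle. The domain of $\exp_z$ is open, so by maximality there are points
$$b_-=(-\tau_-,y_-),\qquad b_+=(\tau_+,y_+),\qquad |y_\pm|\le w,$$
that are sent to $\Sigma$. The open segment from $b_-$ to $b_+$ lies in the free rectangle. Its image is therefore a saddle connection $s$, and
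\begin{equation}
\label{eq:length}
|s|\le\tau_-(z)+\tau_+(z)+2w .
\end{equation}
The \emph{tube} $\Tub(s)$ is the set of all $z\in M_w$ that give rise to $s$ in this way.

If $\beta\in(-\pi/2,\pi/2)$ is the angle from $z$ to $s$, then
\begin{equation}
\label{eq:angle}
y_+-y_-=|s|\sin\beta,\qquad \tau_-+\tau_+=|s|\cos\beta .
\end{equation}
In particular $|\sin\beta|\le 2w/r_0$.

\begin{lemma}
For every saddle connection $s$ we have $\mu(\Tub(s))\le4w^2$. Moreover, if $K\subset O\subset M$ with $K$ compact and $O$ open, then for all $w$ sufficiently small (depending on $X,K,O$) and all $s$,
$$\mu\big(K\cap\Tub(s)\big)\le4w^2\,\eta_s(O).$$
\label{lemma:tube}
\end{lemma}

\begin{proof}
For $z\in\Tub(s)$, put $h=\tau_-+\tau_+$ and $\lambda=\tau_-/h$. We claim that $z$ is determined by
$$(y_-,y_+,\lambda)\in[-w,w]^2\times(0,1).$$
Indeed, $\beta$ is determined by \eqref{eq:angle}. The segment from $b_-$ to $b_+$ crosses the vertical axis at the point $(0,y)$, where $y=(1-\lambda)y_-+\lambda y_+$. This point corresponds to the point of $s$ at distance $\lambda|s|$ from its start. Let $s_\lambda\in M$ be the tangent vector to $s$ there. Then $z$ is obtained by rotating $s_\lambda$ through the angle $-\beta$, and transporting the result a signed distance $-y$ perpendicular to itself.

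Next we compute $\mu$ in these coordinates. Near $z$, a unit vector is specified by its angle, by the signed distance from its line to $b_-$, and by its position along that line. Liouville measure is thus $d\beta\,dy_-\,d\tau_-$. By \eqref{eq:angle}, we have $dy_+=h\,d\beta$ when $y_-$ is fixed. Also $d\tau_-=h\,d\lambda$ when $\beta$ and $y_-$ are fixed. Hence
$$d\mu=dy_-\,dy_+\,d\lambda ,$$
and the first bound follows.

For the second bound, note that $s_\lambda$ is obtained from $z$ by a transport of length at most $w$ and a rotation by at most $\arcsin(2w/r_0)$. So if $w$ is small and $z\in K$, then $s_\lambda\in O$. The set of $\lambda$ with $s_\lambda\in O$ has measure $\eta_s(O)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
For large $R$, set
\begin{equation}
\label{eq:choice}
T=\frac R5,\qquad w=10^4\cdot\frac{A}{\Theta}\cdot\frac{\log R}{R}.
\end{equation}
Then $wT=2000\,(A/\Theta)\log R$, and $\log(2/w)\le\log R$. Proposition \ref{prop:empty} gives
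\begin{equation}
\label{eq:small}
\bar\mu\big(F(w,T)\big)\le\frac1{10},\qquad \bar\mu\big(F(w/2,T/2)\big)\le\frac15 .
\end{equation}
(The second inequality is for use in Section \ref{sec:local}.)

If $\tau_+(z)>2T$, then $\phi_Tz\in F(w,T)$ by \eqref{eq:translate}. Since the flow preserves $\mu$, the set $\{\tau_+>2T\}$ has $\bar\mu$-measure at most $1/10$. The same holds for $\{\tau_->2T\}$. So for large $R$, the set
$$G=\{z\in M_w:\ \tau_-(z)\le2T\text{ and }\tau_+(z)\le2T\}$$
satisfies $\bar\mu(G)\ge1/2$. By \eqref{eq:length} and the inequality $4T+2w\le R$,
\begin{equation}
\label{eq:cover}
G\subset\bigcup_{|s|\le R}\Tub(s).
\end{equation}
Lemma \ref{lemma:tube} now gives $4w^2N(R)\ge\mu(G)\ge\pi A$. Hence
\begin{equation}
\label{eq:final}
N(R)\ge\frac{\pi A}{4w^2}=\frac{\pi}{4\cdot10^8}\cdot\frac{\Theta^2}{A}\cdot\frac{R^2}{(\log R)^2}\ge c_0\cdot\frac{\Theta^2}{A}\cdot\frac{R^2}{(\log R)^2}.
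\end{equation}
\end{proof}

\section{Proof of Theorem \ref{thm:sector} (Sectors)}
\label{sec:sector}

We begin with a version for flat cone surfaces of Dozier's Ces\`aro-type bound (\cite{dozier2019}, Lemma 3.3). In place of the bound on the shortest saddle connection of a deformed surface, we use the volume argument behind Kac's lemma on return times.

\begin{lemma}
For every sector $I$ and all $R$ sufficiently large (depending on $X$ and $I$),
$$\sum_{s}\frac1{|s|}\ge\frac{|I|^2}{400A}\,R,$$
where the sum is over saddle connections of length at most $R$ with initial direction in $I$.
\label{lemma:cesaro}
\end{lemma}

\begin{proof}
Choose a finite union $I'$ of closed arcs in the interior of $I$, with $|I'|\ge|I|/2$. Set
$$w=\frac{8\pi A}{|I|R},$$
and take $R$ large enough that $w<r_0/4$.

Let $\xi\in I'$ be a direction at a vertex $p$, and let $|y|\le w$. The open half-disk of radius $r_0$ in the right half-plane maps to $X'$ by a local isometry that sends the origin to $p$ and the positive horizontal axis to the direction $\xi$. (If $\theta_p<\pi$, the half-disk wraps around the cone.) For small $t>0$, let $z(\xi,y,t)\in M$ be the image of the vector $(1,0)$ at the point $(t,-y)$. This vector lies in $M_w$, and it has $\tau_-=t$ and $y_-=y$.

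The quantity $h(\xi,y)=\tau_-+\tau_+\in(0,\infty]$ does not depend on $t$. Using the geodesic flow, we extend the definition of $z(\xi,y,t)$ to all $0<t<h(\xi,y)$, and we still have $\tau_-=t$.

The map $(\xi,y,t)\mapsto z(\xi,y,t)$ is injective. To see this, note that $t=\tau_-(z)$. The rear side of the maximal free rectangle at $z$ consists of two radial segments at $p$ of length at most $2w<r_0$, so only one of its points is sent to $\Sigma$. This point determines $p$, $\xi$ and $y$. As in the proof of Lemma \ref{lemma:tube}, the map takes $d\xi\,dy\,dt$ to $\mu$. Therefore
$$\int_{I'}\int_{-w}^{w}h(\xi,y)\,dy\,d\xi\le\mu(M)=2\pi A .$$
The domain of integration has measure at least $w|I|$. The subset on which $h>R/2$ has measure at most $4\pi A/R=w|I|/2$. So $h\le R/2$ on a set of measure at least $w|I|/2$.

Each $(\xi,y)$ in this set gives a saddle connection $s$ starting at $p$, with $|s|\le R/2+2w\le R$. Its initial direction is $\xi+\beta$, where $|\sin\beta|\le2w/r_0$. For large $R$ this direction lies in $I$.

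Finally, fix $s$ and $y$. By \eqref{eq:angle}, $\sin\beta$ is confined to an interval of length $2w/|s|$. Since $\beta$ is small, $\xi$ is confined to an interval of length at most $3w/|s|$. So the pairs $(\xi,y)$ that give $s$ form a set of measure at most $6w^2/|s|$. Summing over $s$, we get
$$\sum_s\frac1{|s|}\ge\frac{|I|}{12w}=\frac{|I|^2}{96\pi A}\,R\ge\frac{|I|^2}{400A}\,R .$$
\end{proof}

\begin{rmk}
Suppose that $N(R,I)=O(R^2)$. Then Lemma \ref{lemma:cesaro} and Lemma 3.4 of \cite{dozier2019} give $N(R,I)\ge cR^2$ for all large $R$, with some $c>0$. So the conjectured lower bound can only fail on a surface where the quadratic upper bound also fails.
\end{rmk}

Without an upper bound, the sum in Lemma \ref{lemma:cesaro} might be dominated by a surplus of much shorter saddle connections. But such a surplus keeps the count large over a long range of scales.

\begin{proof}[Proof of Theorem \ref{thm:sector}]
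Let $\kappa=|I|^2/A$ and $n(t)=e^{-2t}N(e^t,I)$, and let $E=\{t\in\R: n(t)\ge10^{-4}\kappa\}$. Choose $t_0$ such that Lemma \ref{lemma:cesaro} holds for $R\ge e^{t_0}$.

Let $t\ge t_0$. Grouping the saddle connections with lengths in $(e^{t-j-1},e^{t-j}]$, for $j=0,1,2,\dots$, we get
$$\frac{\kappa}{400}\,e^t\le\sum_{j\ge0}\frac{N(e^{t-j},I)}{e^{t-j-1}}=e^{t+1}\sum_{j\ge0}n(t-j)\,e^{-j}.$$
Since $\sum_{j\ge0}e^{-j/2}<3$, there is an integer $j\ge0$ with
$$n(t-j)\ge\frac{\kappa}{1200\,e}\,e^{j/2}.$$
The function $N(R,I)$ is nondecreasing in $R$. So for $0\le u\le(j+1)/4$,
$$n(t-j+u)\ge e^{-2u}\,n(t-j)\ge\frac{\kappa}{1200\,e^{3/2}}\ge10^{-4}\kappa .$$
Thus $E$ contains the first quarter of the interval $[t-j,t+1]$. Also $t-j\ge\log r_0$, because $n(t-j)>0$.

Now repeat the argument with $t-j-1$ in place of $t$, and continue for as long as the new value is at least $t_0$. This produces consecutive intervals that cover $[t_0+1,t+1]$ and lie in $[\log r_0,t+1]$. The set $E$ contains a quarter of each of them. Hence $E\cap[\log r_0,t+1]$ has measure at least $(t-t_0)/4$ for every $t\ge t_0$, which proves the theorem.
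\end{proof}

\section{Proof of Theorem \ref{thm:local} (Local lower bound)}
\label{sec:local}

\paragraph{Idea of proof.}
Proposition \ref{prop:empty} shows that the tubes miss only a small part of $M$. That part could still contain all of a small open set $O$. To rule this out, we show that the missed part is spread evenly over phase space. The relevant statement, proved in Section \ref{sec:energy}, is the following.

\begin{prop}
Suppose that $X$ has infinite holonomy group. Let $B_n=[-a_n,b_n]\times[-w_n,w_n]$ be rectangles with $a_n,b_n\ge w_n>0$ and $w_n\min(a_n,b_n)\to\infty$. Then for every measurable $K\subset M$,
$$\limsup_{n\to\infty}\mu\big(K\cap F(B_n)\big)\le\mu(K)\cdot\limsup_{n\to\infty}\bar\mu\big(F(\tfrac12B_n)\big).$$
\label{prop:spread}
\end{prop}

The condition $\tau_+>2T$ says that a rectangle lying entirely in front of $z$ is free, while the proposition needs some room behind $z$ as well. We will extend the rectangle backwards by an amount that is small compared to $T$, but large compared to $1/w$.

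\begin{proof}[Proof of Theorem \ref{thm:local}]
We may assume that $O$ is nonempty. Choose a compact $K\subset O$ with $\mu(K)\ge\frac9{10}\mu(O)$. Let $T$ and $w$ be as in \eqref{eq:choice}, and put
$$a=\frac{T}{\sqrt{\log R}},\qquad B=[-a,2T]\times[-w,w].$$
Then $aw\to\infty$ as $R\to\infty$. If $\frac12B$ is free at $z$, then $\phi_{T/2}z\in F(w/2,T/2)$. So $\bar\mu(F(\frac12B))\le1/5$ by \eqref{eq:small}. Applying Proposition \ref{prop:spread} along sequences $R_n\to\infty$, we get
$$\limsup_{R\to\infty}\mu\big(K\cap F(B)\big)\le\frac{\mu(K)}5 .$$

Next, $\{\tau_+>2T\}\subset F(B)\cup Y$, where
$$Y=\{z\in M_w:\ \tau_+(z)>2T\text{ and }\tau_-(z)\le a\}.$$
For $0\le t\le2T$, the function $\tau_-$ takes values in $(t,t+a]$ on $\phi_tY$. So the sets $\phi_{2ja}Y$, for integers $0\le j\le T/a$, are pairwise disjoint. It follows that $\bar\mu(Y)\le a/T$, which tends to $0$. Therefore
$$\limsup_{R\to\infty}\mu\big(K\cap\{\tau_+>2T\}\big)\le\frac{\mu(K)}5 .$$
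The same argument with the rectangle $[-2T,a]\times[-w,w]$ gives the same bound for $\{\tau_->2T\}$. Also $K\subset M_w$ for large $R$. So the set $G$ of Section \ref{sec:lower} satisfies
$$\liminf_{R\to\infty}\mu(K\cap G)\ge\frac35\,\mu(K)>\frac12\,\mu(O).$$
By \eqref{eq:cover} and the second part of Lemma \ref{lemma:tube}, for large $R$ we have
$$4w^2\sum_{|s|\le R}\eta_s(O)\ge\mu(K\cap G)\ge\frac12\,\mu(O)=\pi A\,\bar\mu(O).$$
The computation in \eqref{eq:final} completes the proof.
\end{proof}

\section{Proof of Propositions \ref{prop:empty} and \ref{prop:spread} via an energy inequality}
\label{sec:energy}

\subsection{Outline of proof}
\begin{itemize}
\item In Section \ref{subsec:energy} we bound the gradient of each angular Fourier mode of a function on $M$ by the \emph{product} of its derivatives along and across the flow. This product does not change if we stretch along the flow and shrink across it by the same factor, so the inequality plays the role of renormalization.
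\item In Section \ref{subsec:cutoff} we replace the indicator function of $F(w,T)$ by a Lipschitz function $v$, whose two derivatives have sizes $1/T$ and $1/w$. The average of $v$ over directions then has Dirichlet energy $O(1/(wT))$.
\item This average vanishes on disks of radius $w/2$ about the vertices, which have capacity of order $1/\log(1/w)$. In Section \ref{subsec:capacity} we conclude that its mean is small. This is the only source of the logarithm.
\item Section \ref{subsec:complete} completes the proofs.
\end{itemize}

\subsection{The energy inequality}
\label{subsec:energy}
In a flat chart with coordinates $(x_1,x_2)$, a point of $M$ is a triple $(x_1,x_2,\theta)$. The vector fields
$$D=\cos\theta\,\partial_{x_1}+\sin\theta\,\partial_{x_2},\qquad D^\perp=-\sin\theta\,\partial_{x_1}+\cos\theta\,\partial_{x_2}$$
do not depend on the chart. They commute and preserve $\mu$. Norms and inner products below are those of $L^2(M,\mu)$, unless another space is indicated.

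Let $r_\psi$ be rotation by $\psi$ in the fibers of $M$. The \emph{$k$th mode} of a function $v$ is
$$v_k(z)=\frac1{2\pi}\int_0^{2\pi}v(r_\psi z)\,e^{-ik\psi}\,d\psi .$$
In a chart, $v_k$ is $e^{ik\theta}$ times a function of $(x_1,x_2)$. The modes are orthogonal and sum to $v$. We regard $v_0$ as a function on $X'$.

\begin{lemma}
If $v$ is a Lipschitz function with compact support in $M$, then for every integer $k$,
$$\|Dv_k\|^2+\|D^\perp v_k\|^2\le4\,\|Dv\|\cdot\|D^\perp v\| .$$
\label{lemma:energy}
\end{lemma}

\begin{proof}
Put $L_\pm=\frac12(D\mp iD^\perp)$, so that
$$D=L_++L_-,\qquad -iD^\perp=L_+-L_- .$$
In a chart, $L_\pm=\frac12e^{\pm i\theta}(\partial_{x_1}\mp i\partial_{x_2})$. Hence $(L_\pm v)_n=L_\pm v_{n\mp1}$.

The operators $L_+$ and $L_-$ commute, and the formal adjoint of $L_+$ is $-L_-$. So for smooth $f$ with compact support in $M$,
$$\|L_+f\|^2=-\langle L_-L_+f,f\rangle=-\langle L_+L_-f,f\rangle=\|L_-f\|^2 .$$
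By approximation, the equality $\|L_+f\|=\|L_-f\|$ also holds for Lipschitz $f$ with compact support. Each $v_k$ is such a function, so we may define
$$e_k=\|L_+v_k\|^2=\|L_-v_k\|^2 .$$
Note that $\sum_ke_k=\|L_+v\|^2<\infty$.

For each $n$ we have
$$(Dv)_n=L_+v_{n-1}+L_-v_{n+1},\qquad(-iD^\perp v)_n=L_+v_{n-1}-L_-v_{n+1},$$
and therefore
$$\operatorname{Re}\big\langle(Dv)_n,(-iD^\perp v)_n\big\rangle=e_{n-1}-e_{n+1}.$$
Sum this over $n=k+1,k+3,k+5,\dots$. The right side telescopes to $e_k$. By Cauchy-Schwarz and the orthogonality of the modes, the left side is at most $\|Dv\|\cdot\|D^\perp v\|$. Finally, the parallelogram law gives $\|Dv_k\|^2+\|D^\perp v_k\|^2=4e_k$.
\end{proof}

\subsection{A cutoff for free rectangles}
\label{subsec:cutoff}

\begin{lemma}
Let $B=[-a,b]\times[-w,w]$, where $m=\min(a,b)\ge w>0$. There is a Lipschitz function $v:M\to[0,1]$ with compact support such that
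\begin{enumerate}
\item[(i)] $v=1$ on $F(B)$, and $v=0$ outside $F(\frac12B)$;
\item[(ii)] $v=0$ over the $w/2$-neighborhood of $\Sigma$;
\item[(iii)] for every integer $k$,
$$\|Dv_k\|^2+\|D^\perp v_k\|^2\le\frac{32\pi A}{mw}.$$
\end{enumerate}
\label{lemma:cutoff}
\end{lemma}

\begin{proof}
For $z\in M$, let $\rho(z)=\sup\{r>0:\ rB\text{ is free at }z\}$. Since $rB$ contains the disk of radius $rw$ about the origin, a vector $z$ based at $x$ satisfies
\begin{equation}
\label{eq:rho}
0<\rho(z)\le\dist(x,\Sigma)/w .
\end{equation}

Let $c=(t,y)$ be a short vector, and put $\delta=\max(|t|/m,|y|/w)$. For $r>\delta$ we have $(r-\delta)B+c\subset rB$. By \eqref{eq:translate}, this gives $\rho(z_c)\ge\rho(z)-\delta$. Exchanging the roles of $z$ and $z_c$, we get
$$|\rho(z_c)-\rho(z)|\le\max\big(|t|/m,\ |y|/w\big).$$
A rotation through a small angle $\psi$ maps $B$ into $(1+C|\psi|)B$, where $C$ depends on $B$. So $\rho$ is Lipschitz along the fibers too. Thus $\rho$ is locally Lipschitz on $M$, and almost everywhere
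$$|D\rho|\le1/m,\qquad|D^\perp\rho|\le1/w .$$

Now define $v=\min\big(1,\max(0,2\rho-1)\big)$. Property (i) is immediate. Property (ii) follows from \eqref{eq:rho}, and it implies that $v$ has compact support and is Lipschitz. Since $|Dv|\le2/m$ and $|D^\perp v|\le2/w$, we have
$$\|Dv\|\cdot\|D^\perp v\|\le\frac{4\mu(M)}{mw}=\frac{8\pi A}{mw}.$$
So (iii) follows from Lemma \ref{lemma:energy}.
\end{proof}

\subsection{The capacity of the vertices}
\label{subsec:capacity}

\begin{lemma}
There is $w_0(X)>0$ with the following property. Let $0<w<w_0(X)$, and let $f:X\to\R$ be a Lipschitz function that vanishes on the $w/2$-neighborhood of $\Sigma$. Then the mean $\bar f=\frac1A\int_Xf$ satisfies
$$\Theta\,\bar f^{\,2}\le\frac54\,\log(1/w)\int_X|\nabla f|^2 .$$
\label{lemma:capacity}
\end{lemma}

\begin{proof}
Use polar coordinates $(r,\psi)$ on the cone of radius $r_0$ about a vertex $p$. Along each ray, Cauchy-Schwarz gives
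$$f(r_0,\psi)^2=\left(\int_{w/2}^{r_0}\partial_rf\,dr\right)^2\le\log(2r_0/w)\int_{w/2}^{r_0}|\partial_rf|^2\,r\,dr .$$
Let $m_p$ be the mean of $f$ on the circle $r=r_0$. Integrating over $\psi\in[0,\theta_p)$ and summing over $p$, we get
$$\sum_{p\in\Sigma}\theta_p\,m_p^2\le\log(2r_0/w)\int_X|\nabla f|^2 .$$

The surface $X$ is bi-Lipschitz to a smooth closed connected surface, so the Poincar\'e and trace inequalities hold on it. They give $|m_p-\bar f|\le C\|\nabla f\|_{L^2(X)}$, with $C$ depending only on $X$. By the triangle inequality,
$$\sqrt\Theta\,|\bar f|\le\Big(\sqrt{\log(2r_0/w)}+C\sqrt\Theta\Big)\,\|\nabla f\|_{L^2(X)} .$$
For small $w$, the square of the factor in parentheses is at most $\frac54\log(1/w)$.
\end{proof}

\subsection{Completing the proof}
\label{subsec:complete}

\begin{proof}[Proof of Proposition \ref{prop:empty}]
Let $v$ be the function given by Lemma \ref{lemma:cutoff} for $B=[-T,T]\times[-w,w]$. By (ii), $v_0$ extends to a Lipschitz function on $X$ that vanishes on the $w/2$-neighborhood of $\Sigma$. By (i), its mean satisfies
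$$\bar v_0=\int_Mv\,d\bar\mu\ge\bar\mu\big(F(w,T)\big).$$
At every point of $M$ where $v_0$ is differentiable, $|Dv_0|^2+|D^\perp v_0|^2=|\nabla v_0|^2$. So (iii) with $k=0$ reads
$$2\pi\int_X|\nabla v_0|^2\le\frac{32\pi A}{wT}.$$
Lemma \ref{lemma:capacity} now gives
$$\Theta\,\bar\mu\big(F(w,T)\big)^2\le\frac54\,\log(1/w)\cdot\frac{16A}{wT}=\frac{20A\log(1/w)}{wT}.$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:spread}]
Let $v^{(n)}$ be the function given by Lemma \ref{lemma:cutoff} for $B_n$. Pass to a subsequence along which $\mu(K\cap F(B_n))$ tends to its upper limit, and $v^{(n)}$ converges weakly in $L^2(M)$ to some function $u$.

For each $k$, the modes $v^{(n)}_k$ converge weakly to $u_k$. By (iii) and the hypothesis on $B_n$, their derivatives along $D$ and $D^\perp$ tend to $0$ in $L^2$. Hence $Du_k=D^\perp u_k=0$ as distributions. So in each connected chart, $u_k$ is a constant multiple of $e^{ik\theta}$.

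Since $X'$ is connected, $u_0$ is constant. For $k\ne0$, continuing $u_k$ around a loop whose holonomy is rotation by $\psi$ multiplies the constant by $e^{\pm ik\psi}$. The holonomy group is infinite, so it contains a rotation with $e^{ik\psi}\ne1$. Thus $u_k=0$ for all $k\ne0$, and $u$ is constant. By (i), its value is
$$u=\lim_{n\to\infty}\int_Mv^{(n)}\,d\bar\mu\le\limsup_{n\to\infty}\bar\mu\big(F(\tfrac12B_n)\big).$$
Using (i) once more, we conclude that
$$\lim_{n\to\infty}\mu\big(K\cap F(B_n)\big)\le\lim_{n\to\infty}\int_Kv^{(n)}\,d\mu=u\cdot\mu(K),$$
which gives the result.
\end{proof}

\section{Open questions}
\label{sec:questions}

\begin{question}
Does Proposition \ref{prop:empty} hold without the factor $\log(1/w)$, if the constant is allowed to depend on $X$?
\end{question}

If so, we could take $w$ to be a constant multiple of $1/R$ in \eqref{eq:choice}. This would give $N(R)\ge cR^2$ for all large $R$, and hence Gutkin's cubic lower bound for convex polygons. Lemma \ref{lemma:capacity} is sharp for general functions, so a proof would need more information about $v_0$ near the vertices.

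\begin{question}
Is $\liminf_{R\to\infty}\log N(R,I)/\log R\ge2$ for every sector $I$?
\end{question}

Theorem \ref{thm:sector} gives this with $\limsup$ in place of $\liminf$. Theorem \ref{thm:local} controls where saddle connections travel, but not where they begin.

\begin{question}
Suppose that $X$ has infinite holonomy group. Does the average of the measures $\eta_s$ over $|s|\le R$ converge weakly to $\bar\mu$?
\end{question}

This would be the irrational counterpart of the equidistribution theorem of \cite{dozier2019}. Theorem \ref{thm:local} supplies a local lower bound, but we have no matching upper bound.

\end{document}
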